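\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HS}{(H\mbox{-}SD)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{\Large Convergence and non-oscillation of Hessian Riemannian\\ gradient flows on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We consider the gradient flow on a polyhedron for the Hessian metric generated by a kernel with $\theta''(s)=s^{-\alpha}$. For every $\alpha\ge1$ and every real analytic objective, convex or not, each bounded trajectory is shown to have finite length and to converge to a Karush--Kuhn--Tucker point. This was known for $\alpha<2$; the new range contains the logarithmic and inverse barriers. For $\alpha\neq2$ the result follows from a general theorem: a gradient trajectory of a function definable in a polynomially bounded o-minimal structure does not oscillate. That theorem proves the non-oscillation conjecture of Moussu and Kurdyka for analytic gradients, and hence the existence of the limit of tangents. The logarithmic barrier is treated by an induction on time scales. An example shows that for this barrier a $C^\infty$ convex objective may have no convergent trajectory.

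\section{Introduction}

We are concerned with the asymptotic behavior of interior gradient trajectories for
$$
\min\{f(x)\mid x\in\overline C\cap\A\},\leqno(P)
$$
where $C=\{g_1>0,\dots,g_N>0\}$ is an open polyhedron of $\R^n$ and $\A$ is an affine subspace. Following Alvarez, Bolte and Brahic \cite{ABB}, one equips $\F=C\cap\A$ with the metric $H=\nabla^2h$, where $h=\sum_i\theta(g_i)$, and studies
$$
\HS\qquad \dot x+\nabla_Hf_{|\F}(x)=0,\quad x(0)\in\F .
$$
The convergence theorem of that paper \cite[Theorem 4.2]{ABB} says that if $(P)$ has a solution, $f$ is quasi-convex and $h$ is a Bregman function, then $x(t)$ tends to a point satisfying the first order optimality condition. The Bregman condition forces $h$ to be finite on the boundary, and so excludes the classical barriers. Our aim is to remove both this condition and quasi-convexity when $f$ is tame, for the whole scale of kernels $\theta''(s)=s^{-\alpha}$, $\alpha\ge1$.

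The best previous result is due to Chen, Fan and So \cite{CFS}. They prove convergence of bounded trajectories for o-minimal objectives and kernels with closed domain, which on our scale means $\alpha<2$. Their change of variables makes the metric Euclidean and keeps the trajectory bounded, so that the Kurdyka--\L ojasiewicz inequality applies. For $\alpha\ge2$ the transformed trajectory escapes to infinity, and they show that their inequality already fails for a linear function and the logarithmic barrier. For this barrier, that is, for the affine scaling flow, convergence was known for linear objectives \cite{AM} and for convex analytic ones with bounded solution set \cite{QL}.

Our main result (cf.\ Theorem \ref{T:main}) gives finite length and convergence for all $\alpha\ge1$. We use the same change of variables, and must then show that each coordinate of an unbounded gradient trajectory has a limit. This is related to Thom's gradient conjecture, proved by Kurdyka, Mostowski and Parusi\'nski \cite{KMP} and extended to o-minimal structures in \cite{KP} and, in full generality, by Do, Jentzen and Kuckuck \cite{DJK}. Those theorems control the direction of the trajectory, but not its bounded coordinates.

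In section \ref{S:NO} we prove that a definable gradient trajectory is eventually inside or eventually outside every definable set (cf.\ Theorem \ref{T:NO}). For analytic gradients this is the non-oscillation, or finiteness, conjecture of Moussu and Kurdyka; see \cite{K}, \cite[\S2]{KMP}. It was known in the plane, on analytic surfaces with an isolated singularity \cite{GS}, and in special cases in $\R^3$ \cite{Sa}, and it is listed as open in \cite{DJK}. The proof approximates the trajectory by definable graphs of increasing dimension. Around each graph we use a version with parameters of two known tools: the estimate of length by a curve of least slope \cite{K,DK}, and the control functions of \cite{KMP}. For the use of ordered fields of germs in the study of oscillation, see \cite{CMR}.

Section \ref{S:log} treats $\alpha=2$, where the change of variables is logarithmic and Theorem \ref{T:NO} does not apply. We split off one asymptotic direction at a time, using the polyhedral structure of logarithmic limit sets \cite{Al}. These directions play the part of the characteristic exponents of \cite{KMP}. A similar hierarchy of time scales appears for Kempf--Ness flows in \cite{HKKP}.

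{\bf Notations.} The Euclidean product and norm are $\ip\cdot\cdot$ and $|\cdot|$. We write $\xi\asymp\zeta$ if $\xi=O(\zeta)$ and $\zeta=O(\xi)$, and $L$ denotes a positive constant. A curve defined on $[0,T)$ has a property \emph{eventually}, or \emph{at late times}, if it has it for all $t$ near $T$. Sections \ref{S:NO} and \ref{S:log} are independent of each other and of $(P)$, and their notation is local.

\section{Preliminaries}

\subsection{The problem and the flow}

The functions $g_i$ are affine, their gradients span $\R^n$, and $\F\ne\emptyset$. The kernel satisfies
\begin{equation}\label{E:kernel}
\theta''(s)=s^{-\alpha}\quad(s>0),\qquad\alpha\ge1 .
\end{equation}
Up to a constant factor, which only rescales time, this covers all the kernels of \cite[\S4.4]{ABB}: the entropies ($\alpha=1$), the fractional powers ($1<\alpha<2$), the logarithmic barrier ($\alpha=2$) and the inverse barrier ($\alpha=3$). We assume that $f\in C^1(\R^n)$ has a locally Lipschitz gradient. With $\A_0=\A-\A$, the system $\HS$ reads $\dot x\in\A_0$, $\nabla^2h(x)\dot x+\nabla f(x)\in\A_0^\perp$. Hence the function $D_h(y,x)=h(y)-h(x)-\ip{\nabla h(x)}{y-x}\ge0$ satisfies
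\begin{equation}\label{E:D}
\frac d{dt}D_h(y,x(t))=\ip{\nabla f(x(t))}{y-x(t)},\qquad y\in\F .
\end{equation}
The optimality condition at $x^*\in\overline\F$ is
$$
({\cal O})\qquad \ip{\nabla f(x^*)}{y-x^*}\ge0\quad\hbox{for all }y\in\overline\F .
$$

\subsection{Definable functions}\label{S:def}

We fix a polynomially bounded o-minimal structure on the real field that contains all real power functions; \emph{definable} refers to it. The basic example is $\R_{\rm an}^{\R}$ \cite{Mi}, which contains the semialgebraic sets, the bounded subanalytic sets, and the restrictions of analytic functions to compact balls. Cell decomposition, monotonicity and definable choice \cite{vdD} are used freely. We also need two published results.

\smallskip\noindent{\it Growth} \cite{Mi}. A positive definable function of one variable satisfies $\xi(y)\sim cy^\nu$ and $y\xi'(y)/\xi(y)\to\nu$ as $y\to+\infty$. In a definable family only finitely many exponents $\nu$ occur.

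\smallskip\noindent{\it Preparation} \cite{DS}. The common domain of finitely many definable functions $\xi_i(x,y)$, $y\in\R$, can be partitioned into finitely many cells, on each of which
$$
\xi_i(x,y)=a_i(x)\,|y-\vartheta(x)|^{\nu_i}\,U_i(x,y),\qquad \tfrac12\le U_i\le2,
$$
with $a_i,\vartheta$ definable and $\nu_i\in\R$.

\smallskip
The following consequence is standard.

\begin{lemma}\label{L:grad}
If $\xi$ is definable on $\R^k$, $k\ge1$, there is a closed definable set $Z$ with $\dim Z<k$, off which $\xi$ is $C^1$ and $|d\xi|\le L|\xi|/\dist(\cdot,Z)$.
\end{lemma}
\begin{proof}
It suffices to treat the last partial derivative. Let $Z$ contain the boundaries of the cells of a preparation of $\xi$ and the graphs of the functions $\vartheta$. Enlarge it so that, on each vertical segment avoiding $Z$, either $\xi\equiv0$, or $\xi\neq0$ and $|\partial_k\xi/\xi|$ is monotone. On the vertical segment centered at $x$ with half-length $\frac12\dist(x,Z)$, the function $\log|\xi|$ has bounded oscillation. On one half of this segment $|\partial_k\log|\xi||$ is at least its value at $x$.
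\end{proof}

\begin{definition}
A curve is {\rm non-oscillating} if, for every definable set $Z$, it is eventually in $Z$ or eventually outside $Z$.
\end{definition}

\section{Trajectory convergence and an example}

\subsection{The convergence theorem}

\begin{theorem}\label{T:main}
Assume \eqref{E:kernel} and that $f$ is definable on every ball; for instance, $f$ is real analytic or semialgebraic. Then every bounded maximal solution of $\HS$ is defined for all $t\ge0$, has finite Euclidean length, and converges to a point $x^*$ satisfying $({\cal O})$. If $f$ is convex, $x^*$ solves $(P)$. If $\alpha\ne2$, the solution is non-oscillating.
\end{theorem}
\begin{proof}
Fix $y\in\F$. By \eqref{E:D}, $D_h(y,x(t))$ grows at most linearly. Since $\alpha\ge1$, $D_h(y,x)\to+\infty$ when $x$ is bounded and some $g_i(x)\to0$. So $x(t)$ stays in a compact subset of $\F$ on bounded time intervals, and is global.

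Let $\psi$ be a primitive of $s^{-\alpha/2}$. The map $x\mapsto u=(\psi(g_i(x)))_{i\le N}$ embeds $\F$ isometrically in the Euclidean space $\R^N$. Restrict it to an open ball containing the trajectory, call $M$ the image, and let $F$ be $f$ read on $M$. Then $\dot u=-\nabla_MF(u)$.

If $\alpha\neq2$, then $M$ and $F$ are definable, so $u$ and $x$ are non-oscillating by Theorem \ref{T:NO}. Each $\dot x_i$ is a definable function of $x$. Therefore each $x_i$ is eventually monotone, and the length is finite. If $\alpha=2$, then $g_i(x)=e^{u_i}$ is bounded, and has finite variation by Theorem \ref{T:log}. The $g_i$ determine $x$ affinely, so the length is again finite.

Thus $x(t)\to x^*$, and the right-hand side of \eqref{E:D} tends to $\ip{\nabla f(x^*)}{y-x^*}$. This limit is nonnegative because $D_h\ge0$. Since $\F$ is dense in $\overline\F$, $({\cal O})$ follows. For convex $f$, $({\cal O})$ is sufficient for optimality.
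\end{proof}

\begin{remark}{\rm
The price for dropping the two hypotheses of \cite[Theorem 4.2]{ABB} is that $C$ is polyhedral and $f$ is tame. We do not know whether Theorem \ref{T:main} holds for $\alpha\ge2$ in o-minimal structures that are not polynomially bounded, nor whether trajectories are non-oscillating when $\alpha=2$.}
\end{remark}

\subsection{A smooth convex example}

Tameness cannot be replaced by convexity and smoothness. Related examples are known for central paths \cite{GGK} and for specially constructed Legendre functions \cite{BP}; the next one uses the logarithmic barrier itself.

\begin{proposition}
Let $\F=(-\frac12,\frac12)\times(0,+\infty)$ and $h(x,y)=-\log(\frac14-x^2)-\log y$. There is $f\in C^\infty(\R^2)$, convex on $\overline\F$, for which all solutions of $\HS$ are bounded and none converges.
\end{proposition}
\begin{proof}
Put $\xi=x-\varepsilon\sin\log|y|$ and $f_0=y^2(1+\xi^2)$. After multiplication on both sides by ${\rm diag}(1/y,1)$, the Hessian of $f_0$ is
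$\left(\begin{smallmatrix}2&4x\\4x&2+2x^2\end{smallmatrix}\right)+O(\varepsilon)$ on $\F$. So $f_0$ is convex there for small $\varepsilon>0$. The function $f=\int_0^{f_0}e^{-1/s}ds$ is $C^\infty$, is convex on $\overline\F$, and has the same orbits as $f_0$. Along an orbit $y$ decreases to $0$. With $\tau=-\log y$ and $k(x)=-\log(\frac14-x^2)$,
$$
\frac d{d\tau}k'(x)=\frac{-\xi}{1+\xi^2-\varepsilon\xi\cos\tau},\qquad \xi=x+\varepsilon\sin\tau .
$$
If $x$ had a limit in $(-\frac12,\frac12)$, then $k'(x)$ would converge while its derivative is asymptotic to a nonzero periodic function. If $x\to\pm\frac12$, then $k'(x)\to\pm\infty$ while its derivative has the opposite sign. Both cases are impossible.
\end{proof}

\section{Non-oscillation of gradient trajectories}\label{S:NO}

\begin{theorem}\label{T:NO}
Let $M\subset\R^N$ be a definable $C^2$ submanifold, and let $F\in C^1(M)$ be definable with locally Lipschitz gradient. Every solution $u:[0,T)\to M$ of $\dot u=-\nabla_MF(u)$, bounded or not, is non-oscillating.
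\end{theorem}

The power functions are not needed in this section, so the theorem holds in every polynomially bounded o-minimal structure.

\begin{corollary}
Let a nonconstant gradient trajectory of a real analytic function, for an analytic Riemannian metric, converge to a point. Then it is eventually inside or eventually outside any set that is subanalytic near this point, and its unit tangent has a limit.
\end{corollary}
\begin{proof}
Embed a neighborhood of the point isometrically and analytically in a Euclidean space (Janet--Cartan theorem), and apply Theorem \ref{T:NO}. The unit tangent is a bounded definable function of the position.
\end{proof}

\subsection{Germs}

A \emph{type} on $\R^k$ will mean an ultrafilter $p$ of definable subsets of $\R^k$ containing no set of dimension $<k$. A statement holds \emph{near $p$} if it holds on a member of $p$. This member can be taken open, and we shrink it finitely many times without mention. The germs near $p$ of definable functions form an ordered field $K$. Each germ is $C^3$ and of constant sign near $p$, and has a limit in $[-\infty,+\infty]$ along $p$. The symbols $O$ and $o$ refer to this limit. For $\xi,\zeta\in K$, either $\xi=o(\zeta)$ or $\zeta=O(\xi)$.

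A curve \emph{tends to $p$} if it is eventually in each member of $p$. A continuous curve that eventually avoids each definable set of dimension $<k$ eventually stops crossing the boundary of any definable set. It therefore tends to a type.

A \emph{radius} is a germ $R=\dist(\cdot,Z)$, with $Z$ definable, nonempty and of dimension $<k$. A germ is \emph{small} if it is $o(R)$ for every radius $R$. When $k=0$ there are no radii and $K=\R$. By Lemma \ref{L:grad},
\begin{equation}\label{E:small}
d\rho=o(1),\qquad\rho\,d\xi=o(\xi)\qquad(\rho\hbox{ small},\ \xi\in K).
\end{equation}
The same lemma shows that if $x$ tends to $p$ and $|x'-x|=o(R(x))$ for every radius $R$, then $x'$ tends to $p$ and $\xi(x')=(1+o(1))\xi(x)$ for every $\xi\in K$.

\subsection{Finite length in a tube}\label{S:tube}

Fix a type $p$, with variable $b$, and a definable Riemannian norm $\|\cdot\|$ near $p$. This norm identifies vectors with covectors and defines the gradient $\nabla$. Assume that
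$$
\|\nabla\xi\|=O(|\xi|)\quad\hbox{for every }\xi\in K.\leqno(S)
$$
A \emph{gauge} is a seminorm $\eta(v)=\sum_j|d\xi_j(v)|$ formed from finitely many bounded germs $\xi_j$. Sums and constant multiples of gauges are gauges. Applying $(S)$ to $\xi_j-\lim\xi_j$ gives $\eta=o(\|\cdot\|)$.

We consider definable sets fibered over the $b$-space. \emph{Sections} are definable and defined near $p$, and estimates on a fibered set are uniform on the fibers.

\begin{lemma}\label{L:unif}
On a fibered set, let $\chi$ be a definable field of covectors of the $b$-space, and let $\lambda\ge0$ be a definable function.\\
{\rm (i)} If $\|\chi\|=O(\lambda)$ along every section, then $\|\chi\|=O(\lambda)$ on the whole set.\\
{\rm (ii)} If along every section $|\chi(\cdot)|\le\lambda\,\eta(\cdot)$ for some gauge $\eta$, then one gauge works for the whole set.
\end{lemma}
\begin{proof}
We may assume that the base has positive dimension, so that $K$ has unbounded elements. By definable choice $\chi=0$ where $\lambda=0$, so we may take $\lambda=1$. If $\|\chi\|$ were not bounded, definable choice would give a section along which it is unbounded. This proves (i). In case (ii), the values of $\chi$ on a fiber are bounded by (i), and near $p$ they span a space of constant dimension $k'$. Choose $k'$ sections whose values span at least half the supremum of the possible $k'$-volumes. By Cramer's rule, every value of $\chi$ is a combination of these with coefficients in $[-2,2]$.
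\end{proof}

\begin{definition}
A {\rm tube} is a definable set $\M$ of pairs $(b,z)$, with $z\in\R^l$ uniformly bounded, carrying continuous definable data: a function $F$, a vector $X=(X_b,X_z)$, a covector $(P_b,P_z)$ and a function $q\in[1,4]$. With $a=|P_z|$, we require
\begin{equation}\label{E:T1}
dF=P_b\,db+\ip{P_z}{dz}\quad\hbox{along $C^1$ paths in }\M,
\end{equation}
and, for some gauge $\eta_0$,
\begin{equation}\label{E:T2}
|X_z+P_z|\le\eta_0(X_b),\qquad\|qX_b+P_b\|\le\eta_0(X_b)+O(a).
\end{equation}
An {\rm arc} is an integral curve of $X$ in $\M$ on a compact time interval. A level $c\in K$ is {\rm one-way} if, near $p$, $X(F-c)<0$ wherever $F=c$.
\end{definition}

Here $XF$ means $P_bX_b+\ip{P_z}{X_z}$. Along a section $\sigma$, \eqref{E:T1} gives
\begin{equation}\label{E:sec}
P_b=dF_\sigma-\ip{P_z}{dz_\sigma},
\end{equation}
and $|dz_\sigma|$ is dominated by a gauge because $z_\sigma$ is bounded.

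\begin{lemma}\label{L:basic}
Let $c\in K$ and let $\eta\ge\eta_0$ be a gauge. Then
\begin{align}
\|qX_b+\nabla c\|&=O\big(|F-c|+a+\eta(\nabla c)\big),\label{E:b1}\\
\eta(X_b)&\le2\eta(\nabla c)+o(|F-c|+a).\label{E:b2}
\end{align}
There is a gauge $\eta_c\ge\eta_0$ such that
\begin{equation}\label{E:b3}
|X(F-c)+a^2|\le a\,\eta_c(X_b)\quad\hbox{where }F=c .
\end{equation}
Finally, if $\|qX_b+\nabla c\|=O(e)$ along a family of arcs, for some function $e\geq0$, then along these arcs every gauge $\eta'$ satisfies
\begin{equation}\label{E:b4}
\int\eta'(\nabla c)\,dt\le o(1)\Big(1+\int e\,dt\Big).
\end{equation}
Here $o(1)$ is arbitrarily small for arcs over a suitable member of $p$.
\end{lemma}
\begin{proof}
By \eqref{E:sec}, $(S)$ and Lemma \ref{L:unif}(i), $\|P_b-dc\|=O(|F-c|+a)$. Combine this with \eqref{E:T2} and with $\eta(X_b)\le\eta(\nabla c)+o(\|qX_b+\nabla c\|)$ to obtain \eqref{E:b1} and \eqref{E:b2}. On $\{F=c\}$, \eqref{E:sec} and Lemma \ref{L:unif}(ii) bound $|P_b-dc|$ by $a$ times a gauge, which gives \eqref{E:b3}.

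For a bounded germ $\xi$ we have $X\xi=-q^{-1}d\xi(\nabla c)+o(e)$ along the arcs. Near $p$ the germ $d\xi(\nabla c)$ has constant sign and the oscillation of $\xi$ is $o(1)$. Integration gives \eqref{E:b4}.
\end{proof}

\begin{proposition}\label{P:tube}
For every tube there are germs $c_1<\beta_1<c_2<\dots<\beta_{n-1}<c_n$, a gauge $\eta$ and a constant $L$ such that, over some member of $p$:\\
{\rm (i)} each $\beta_i$ is one-way;\\
{\rm (ii)} in the $i$th {\rm zone} $\{\beta_{i-1}\le F\le\beta_i\}$, where $\beta_0=-\infty$ and $\beta_n=+\infty$, the function $e=a+\eta(\nabla c_i)$ satisfies
$$|F-c_i|+|X_z|+\|qX_b+\nabla c_i\|\le Le;$$
{\rm (iii)} $\int e\,dt\le L$ along every arc contained in one zone.\\
Moreover, there is a finite nonempty set $\Gamma\subset K$ such that a level $c\notin\Gamma$ is one-way whenever $\eta_c(\nabla c)=o(\dist(c,\Gamma))$.
\end{proposition}

In particular, if $b$ tends to $p$ along an integral curve, the curve is eventually in one zone and $z$ has finite length.

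\begin{proof}
\step{Step 1: curves of least slope.} Let $m(b,g)$ be the infimum of $a$ on the part of the fiber over $b$ where $F=g$, with $m=+\infty$ if this part is empty. For fixed $b$, $m$ has finitely many zeros. Otherwise, over some interval of values $g$, we could choose a definable family of curves $z_\varepsilon(g)$ with $F=g$ and $a\le\varepsilon$. By \eqref{E:T1} their speed is at least $1/\varepsilon$. But the curves of a bounded definable family have uniformly bounded length.

Where $0<m<\infty$, choose definably a point $\gamma(b,g)$ of the fiber with $F=g$ and $a\le2m$. There is a finite nonempty $\Gamma\subset K$ cutting the $g$-axis into open bands of two kinds. On a band of the first kind $m\equiv\infty$. On a band of the second kind $0<m<\infty$, $\gamma$ is $C^1$, and $m$ and the coordinates of $\gamma$ are monotone in $g$. Let $\Phi(b,g)$ be the integral over $(-\infty,g]$ of $\sum_j|\partial_g\gamma_j|$, taken to be $0$ on bands of the first kind. It is definable and bounded, and \eqref{E:T1} gives
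\begin{equation}\label{E:Phi}
\Phi_g\ge1/(2m).
\end{equation}
Integrating \eqref{E:Phi} from $F$ to the end of the band at which $m$ is smaller, we get
\begin{equation}\label{E:BL}
\dist(F,\Gamma)=O(a).
\end{equation}
By \eqref{E:b2} and \eqref{E:b3}, a level $c$ is one-way if $a>3\eta_c(\nabla c)$ on $\{F=c\}$. With \eqref{E:BL} this proves the last assertion. It also shows that a level which is not one-way satisfies $\dist(c,\Gamma)=O(\eta_c(\nabla c))$.

\step{Step 2: zones.} Let the $\beta_i$ be those midpoints of consecutive elements of $\Gamma$ that are one-way, and let $c_i$ be any element of $\Gamma$ in the $i$th zone. Let $\eta$ dominate $\eta_c$ for all midpoints $c$, as well as $\eta_0$. If $c'<c''$ are consecutive elements of $\Gamma$ in one zone, then $c''-c'=O(\eta(\nabla(c'+c'')))$. By $(S)$, $\eta(\nabla(c''-c'))=o(c''-c')$. Hence $c''-c'=O(\eta(\nabla c'))$ and $\eta(\nabla c'')\asymp\eta(\nabla c')$. All elements of $\Gamma$ in the $i$th zone are therefore within $O(\eta(\nabla c_i))$ of $c_i$. By \eqref{E:BL}, $|F-c_i|=O(e)$ in this zone. Now (ii) follows from \eqref{E:T2}, \eqref{E:b1} and \eqref{E:b2}, and it remains true if $\eta$ is enlarged.

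\step{Step 3: a Liapounov function.} Along a section in a band of the second kind, \eqref{E:sec} gives
$$\Phi_b+\Phi_gP_b=d[\Phi(b,F_\sigma)]-\Phi_g\ip{P_z}{dz_\sigma},$$
and $1\le2\Phi_ga$ by \eqref{E:Phi}. Apply Lemma \ref{L:unif}(ii) to this covector. Apply it also, using \eqref{E:sec}, to the difference of the covectors $P_b,P_b'$ at two points of one fiber with the same value of $F$. After enlarging $\eta$ we obtain
\begin{equation}\label{E:two}
|\Phi_b+\Phi_gP_b|\le\Phi_ga\,\eta,\qquad|P_b-P_b'|\le(a+a')\eta .
\end{equation}
From now on $\eta$ is fixed. Consider one zone, write $c=c_i$, and set $w=20\eta(\nabla c)$. By (ii),
\begin{equation}\label{E:w}
\eta(X_b)\le w/10+o(a).
\end{equation}
Define $V(b,g)$ as $\Phi$ was defined, but with density $\Phi_g$ where $m>w$ and density $1/w$ where $0<m\le w$. It is definable and continuous, and bounded by \eqref{E:Phi}. Each band splits into at most two sub-bands; let $\Gamma'$ be the set of all their endpoints. We estimate the derivative of $V(b,F)$ along an arc in the zone. Below, $\eta_1$ denotes a sufficiently large gauge, which may depend on $V$.

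On a sub-band with $m>w$, the difference $V-\Phi$ is a bounded germ. By \eqref{E:two}, \eqref{E:w} and \eqref{E:Phi},
$$
XV\le\eta_1(X_b)+\Phi_ga\,(2\eta(X_b)-a)\le\eta_1(X_b)-\tfrac12\Phi_ga^2\le\eta_1(X_b)-a/4 .
$$

On a sub-band with $m\le w$, put $\chi=V_b+P_b/w$. At the points $\gamma(b,g)$ the slope is at most $2w$, so \eqref{E:sec} and Lemma \ref{L:unif}(ii) give $|\chi|\le\eta_1$ there. The second inequality of \eqref{E:two}, with $a'\le2m\le2a$, then gives $|\chi|\le\eta_1+3a\eta/w$ on the whole sub-band. Hence
$$
XV\le\eta_1(X_b)+\frac aw\,(4\eta(X_b)-a)\le\eta_1(X_b)+\frac a2-\frac{a^2}{2w}\le\eta_1(X_b)+\frac w2-\frac a2 .
$$

On the closed set of times at which $F=c'\in\Gamma'$, the function $V$ agrees with the bounded $C^1$ germ $V(b,c')$. At almost every such time $X(F-c')=0$, so that $a\le\eta_{c'}(X_b)$ by \eqref{E:b3}. Integrating over these sets and over the complementary intervals, we find
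$$
\tfrac14\int a\,dt\le\sup V+\int(\eta_1(X_b)+w)\,dt .
$$
By (ii), $\eta_1(X_b)\le\eta_1(\nabla c)+o(e)$. Therefore \eqref{E:b4} yields $\int e\le O(1)+o(1)\int e$, which is (iii).
\end{proof}

\subsection{Two tubes around a graph}\label{S:graph}

Write $u=(x,y)\in\R^k\times\R^l$. Let $p$ be a type on $\R^k$, and let $\varphi\in K^l$ satisfy $d\varphi=O(1)$. Put $s(x)=(x,\varphi(x))$. Choose a definable orthonormal frame $n_1,\dots,n_l$ normal to this graph, and set $\hat z=\sum z_in_i$ for $z\in\R^l$. The germs $ds$ and $n_i$ are bounded, and so have limits along $p$.

\step{The ball tube.} Let $\rho>0$ be small, and let $\kappa=o(1)$ be the tangent vector to the graph defined by $2\ip\kappa{ds}=d\rho$. For $z$ in a fixed ball, set
\begin{equation}\label{E:ball}
u=s(b)+\rho(b)\,\frac{\hat z-|z|^2\kappa}{\sqrt q},\qquad\sqrt q=1+|z|^2|\kappa|^2,\qquad\|v\|=\frac{|ds(v)|}\rho .
\end{equation}
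The fibers are spherical caps. Their curvature is chosen so as to cancel the drift that the variation of $\rho$ would otherwise produce. Condition $(S)$ holds by \eqref{E:small}.

Center the map \eqref{E:ball} at a base point $x$, and rescale $b-x$ and $u-s(x)$ by $\rho(x)$. By \eqref{E:small}, as $x$ tends to $p$ the rescaled map converges in $C^1$, on bounded sets, to the linear isomorphism given by the limits of $ds$ and the $n_i$. The map $(x,\zeta)\mapsto s+\rho\hat\zeta$ has the same limit. Thus, near $p$, both maps are coordinate systems on the region $|y-\varphi(x)|=O(\rho)$.

Let $\iota(v)=v/|v|^2$, and let $Q_v$ be the reflection in $v^\perp$, so that $d\iota_v=|v|^{-2}Q_v$. Then \eqref{E:ball} says that $Y:=\rho\,\iota(u-s)$ equals $\iota(\hat z)-\kappa$. Since $-2\ip Y{ds}=d\rho$,
$$
dY=\frac{d\rho}\rho Y+\frac{|Y|^2}\rho Q_Y(du-ds)=\frac{|Y|^2}\rho\,(Q_Ydu-ds).
$$
Also $dY=|z|^{-2}Q_{\hat z}\,d\hat z-d\kappa$ and $|z|^2|Y|^2=\sqrt q$. Multiplying by $|z|^2Q_{\hat z}$, we obtain
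\begin{equation}\label{E:metric}
|du|=\ell\,|\Omega|,\qquad\Omega=\sqrt q\,\tau+\widehat{dz}+E,
\end{equation}
where $\ell=\rho/\sqrt q$, $\tau=ds/\rho$, $\widehat{dz}=\sum n_i\,dz_i$ and $E=\sum z_i\,dn_i-|z|^2Q_{\hat z}\,d\kappa$.

\step{The cylinder tube.} Let $\D\subset K_{>0}$ be a nonempty set that contains all radii, is upward closed, and is stable under multiplication by positive reals. By cell decomposition, the sets
$$
\{(x,r)\mid x\in U,\ \rho_1(x)<r<\rho_2(x)\},\qquad U\in p,\quad0\le\rho_1\notin\D,\quad\rho_2\in\D,
$$
generate a type $p'$ on $\R^{k+1}$. Along $p'$ we have $r=o(R)$ for each radius $R$ of $p$, and each $\xi\in K$ satisfies $\xi=o(r)$ or $r=o(\xi)$. A definable set of dimension $\le k$ in $\R^{k+1}$ is covered by finitely many graphs $r=\xi(x)$ and a set lying over a lower dimensional subset of $\R^k$. It follows that
\begin{equation}\label{E:rad}
r=O(R')\quad\hbox{for every radius $R'$ of }p'.
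\end{equation}
With base $b=(x,r)$ and fiber $|z|=1$, set
$$
u=s(x)+r\hat z,\qquad\|v\|^2=(|ds(v)|^2+dr(v)^2)/r^2 .
$$
As above, these are coordinates when $r>0$ is $o(R)$ for all radii $R$ of $p$. Condition $(S)$ holds on $p'$ by \eqref{E:rad} and Lemma \ref{L:grad}. Formula \eqref{E:metric} holds with $\ell=r$, $q=1$, $\tau=(ds+\hat z\,dr)/r$ and $E=\sum z_i\,dn_i$.

\begin{lemma}\label{L:istube}
Let $F$ be a definable $C^1$ function on a definable submanifold $M$. In either coordinate system, $M$ is a tube for $X=-\ell^2\nabla_MF$ and the covector $P=-\ip{\Omega X}{\Omega\,\cdot\,}$.
\end{lemma}
\begin{proof}
Condition \eqref{E:T1} is the definition of the gradient. In both cases $\tau\perp\widehat{dz}$, $|\tau v|=\|v\|$, and $|E|$ is dominated by a gauge. Moreover $\ip{\tau v}{Ev'}$ is symmetric in $v,v'$: it is a combination of the second fundamental form of the graph and the Hessian of $\rho$ on the graph. Hence
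\begin{align*}
\ip{P_z}\zeta&=-\ip{X_z}\zeta-\ip{EX_b}{\hat\zeta},\\
P_bv&=-q\ip{\tau X_b}{\tau v}-2\sqrt q\,\ip{EX_b}{\tau v}-\ip{\hat X_z+EX_b}{Ev},
\end{align*}
where, for the cylinder, $\zeta$ and $P_z$ are tangent to the sphere. This gives \eqref{E:T2}.
\end{proof}

Gradient trajectories of $F$ are reparametrized integral curves of $X$.

\subsection{Comparison of scales}

The next lemma shows that the distance to the graph cannot go back and forth between different orders of magnitude. We keep $\varphi$ and $\D$ as above.

\begin{lemma}\label{L:scale}
Let $l\ge2$, and let $u=(x,y)$ be a gradient trajectory of $F$ such that $x$ tends to $p$. Suppose that along $u$ the ratio $|y-\varphi|/\rho$ tends to $0$ for every $\rho\in\D$, and is unbounded for every positive $\rho\notin\D$. Then it tends to $+\infty$ for every positive $\rho\notin\D$.
\end{lemma}
\begin{proof}
We use the cylinder coordinate $r\asymp|y-\varphi|$. Suppose that $r\le\rho_0$ at arbitrarily late times, where $0<\rho_0\notin\D$.

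\step{Step 1: descents.} Apply Proposition \ref{P:tube} to the cylinder tube. Its conclusions hold at all late times at which $r\ge\rho_1$, for some positive $\rho_1\notin\D$. Let $j$ be the lowest zone which, for every positive $\rho\notin\D$, is visited at arbitrarily late times with $r\ge\rho$. Fix $\rho\notin\D$, with $\rho\ge\rho_0+\rho_1$, such that no lower zone is visited at late times with $r\ge\rho$. This $\rho$ is small. Put $\lambda=r/\rho$. Since $\beta_j$ is one-way, the following holds at late times:
\begin{quote}
$(*)$ once $u$ is in zone $j$ with $\lambda\ge1$, it stays in this zone until $\lambda=1$, and the value $\lambda=1$ is reached.
\end{quote}
Write $c=c_j(x,r)$ and $\mu=\ip{\nabla c}{\nabla\log\lambda}$, using the metric of the cylinder base. Since $\|\nabla\log\lambda\|\le2$, there is $L$ such that, during each such stay,
\begin{equation}\label{E:mu}
|F-c|+|X\log\lambda+\mu|\le Le,\qquad\int e\,dt\le L .
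\end{equation}
Prepare $\mu$ in the variable $\lambda$, and multiply $\rho$ by a large constant; this does not affect the preceding statements. We obtain $\mu_0\in K$ and reals $\nu,L'$ such that, for every real $A$ and near $p$,
\begin{equation}\label{E:prep}
\mu\hbox{ lies between }\mu_0\lambda^\nu/L'\hbox{ and }L'\mu_0\lambda^\nu\quad\hbox{for }1\le\lambda\le A.
\end{equation}

A \emph{descent} is an arc in zone $j$ along which $\lambda$ goes from $A$ to $3$ and stays between these values. By $(*)$ and the choice of $j$, there are arbitrarily late descents for every $A>3$. On each of them $|\int\mu\,dt-\log(A/3)|\le L^2$. Therefore $\mu_0>0$. Fix $\varepsilon>0$, small in terms of $\nu$ and $L'$ only. Then fix $A$ so large that $\int\mu\,dt\geq L^2/\varepsilon$ on descents. By \eqref{E:mu}, every late descent contains a time at which
\begin{equation}\label{E:good}
F\le c+\varepsilon\mu .
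\end{equation}
Moreover $\int\mu_0\,dt\asymp1$ on descents.

\step{Step 2: the function $c$ in the ball tube.} Let $(b,z)$ now be the coordinates of the ball tube of scale $\rho$. Regard $c$ as a function of $u$ on the annulus $2\le|z|\le4A$, whose fibers are connected because $l\ge2$. Let $c^0\in K$ be its value along some section. We claim that
\begin{equation}\label{E:claim}
\partial_zc=\mu\,\frac z{|z|^2}+o(\mu_0),\qquad\eta'(\nabla c^0)=o(\mu_0)\ \hbox{ for every gauge }\eta' .
\end{equation}

Denote the cylinder coordinates by $(x_*,r,\omega)$, and put $\zeta=\lambda\omega$. By the $C^1$ convergence noted in section \ref{S:graph}, $\zeta-z=o(1)$, $\partial_z(\zeta-z)=o(1)$ and $\partial_zx_*=o(\rho)$. So if $\Xi$ is a component of $\zeta-z$, or is $\xi(x_*)$ for a bounded $\xi\in K$, then $\Xi$ is bounded and $\partial_z\Xi=o(1)$. Along a section, $\partial_b\Xi=d\Xi_\sigma-\partial_z\Xi\,dz_\sigma$. By Lemma \ref{L:unif}(ii) there is thus a gauge $\eta$ such that, for every vector $W$,
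\begin{equation}\label{E:trans}
|W\Xi|\le\eta(W_b)+o(|W_z|).
\end{equation}

Apply Lemma \ref{L:istube} to the function $c$ on an open subset of $\R^N$, in both coordinate systems. Let $W$ be the resulting field for the ball tube. The field $W^*$ for the cylinder is a multiple of it, with $W=(1+o(1))\lambda^{-2}W^*$. In the cylinder the covector of $c$ is $(dc,0)$. The formulas in the proof of Lemma \ref{L:istube} therefore give
\begin{equation}\label{E:W}
|W^*_\omega|+\|W^*_{(x_*,r)}+\nabla c\|=O\Big(\sum_i|W^*n_i(x_*)|\Big).
\end{equation}
In particular $W^*\zeta=-\mu\zeta$ up to the same error. By \eqref{E:trans}, for a suitable gauge $\eta\ge\eta_0$, this error is $O(\eta(W_b))+o(|W_z|)$, and so is $W\zeta-W_z$. Using \eqref{E:T2} in the ball tube, we get
\begin{equation}\label{E:dz}
\partial_zc=-W_z+O(\eta(W_b))=\mu z/|z|^2+o(\mu_0)+O(H),
\end{equation}
where $H\in K$ is the maximum of $\eta(W_b)$ over a fiber of the annulus.

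Hence $|c-c^0|+|\partial_zc|=O(\mu_0+H)$. Applied to this tube, \eqref{E:b2} and \eqref{E:b1} give
$$
H=O(\eta(\nabla c^0))+o(\mu_0),\qquad\|qW_b+\nabla c^0\|=O(\mu_0+\eta(\nabla c^0)).
$$
On a descent, Proposition \ref{P:tube}(ii) and \eqref{E:W} show that the fields of $F$ and of $c$ differ by $O(e+\mu_0+H)$ in the cylinder coordinates. The two coordinate systems have uniformly equivalent norms and time scales on the annulus. Thus, in the ball tube,
$$
\|qX_b+\nabla c^0\|=O(e+\mu_0+\eta(\nabla c^0))\quad\hbox{on descents.}
$$
For $\eta'\ge\eta$, \eqref{E:b4} now yields $\int\eta'(\nabla c^0)\,dt=o(1)$ on late descents, whereas $\int\mu_0\,dt\asymp1$. Both integrands belong to $K$, so $\eta'(\nabla c^0)=o(\mu_0)$. Then $H=o(\mu_0)$, and \eqref{E:dz} proves \eqref{E:claim}.

\step{Step 3: trapping.} By \eqref{E:claim} and \eqref{E:prep}, $c$ increases along the rays of a fiber, and its oscillation on each sphere of the fiber is $o(\mu_0)$. Let $c^-$ be its maximum on $|z|=2A$, and $c^+$ its minimum on $|z|=4A$. Then $c^+-c^-$ is positive and $\asymp\mu_0$. Let $\Gamma$ be the finite set of Proposition \ref{P:tube} for $F$ in the ball tube $|z|\le4A$. Choose $c^*\in K$ with $c^-<c^*<c^+$ and $\mu_0=O(\dist(c^*,\Gamma))$. Since $c^*-c^0=O(\mu_0)$, condition $(S)$ and \eqref{E:claim} give $\eta'(\nabla c^*)=o(\mu_0)$ for every gauge. So $c^*$ is one-way in the ball tube.

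Passing from $z$ to $\frac32z$ increases $c$ by at least a multiple of $\mu$ that depends only on $\nu$ and $L'$. By the choice of $\varepsilon$, we have $F<c^-<c^*$ at a time where \eqref{E:good} holds. From then on $F<c^*$ until $|z|=4A$. When this value is reached, $F<c^+\le c<\beta_j$, so $u$ is in zone $j$. By $(*)$ it stays there until $\lambda=1$. It thereby makes another descent, and the argument repeats.

Consequently, at late times, every excursion out of the ball tube lies in zone $j$. Since $\mu>0$ on any bounded range of $\lambda\ge1$, \eqref{E:mu} shows that $\lambda$ cannot reach $5Ae^{L^2}$ during such an excursion. This contradicts the unboundedness of $\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{T:NO}}

Stereographic projection is conformal and semialgebraic, so it preserves gradient orbits and definability. We may therefore assume that $M$ is bounded. After adding zero coordinates, we may also assume that $\dim M\le N-2$.

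An \emph{approximating graph of dimension $k$} consists of orthonormal coordinates $u=(x,y)\in\R^k\times\R^l$ in which $x(t)$ tends to a type $p$, together with $\varphi\in K^l$ such that
$$
d\varphi=O(1),\qquad|y-\varphi(x)|=o(R(x))\ \hbox{ along $u$, for every radius }R .
$$
Any point is such a graph with $k=0$. Always $k\le\dim M$, so $l\ge2$. Choose one with $k$ maximal. We will show that $y=\varphi(x)$ eventually, for a suitable $\varphi$. Since $x$ is non-oscillating, this proves the theorem.

If $\psi\in K^l$ satisfies $|y-\psi|=o(R)$ for all radii, then $\psi-\varphi$ is small. So $d\psi=O(1)$ by \eqref{E:small}, and $\psi$ can replace $\varphi$. Put
$$
\D=\{\rho\in K_{>0}\mid |y-\psi|=O(\rho)\hbox{ along $u$, for some }\psi\in K^l\}.
$$
This set contains $1$ and all radii, and has the properties required in section \ref{S:graph}. We claim that
\begin{equation}\label{E:center}
\hbox{for each $\rho\in\D$ there is $\psi\in K^l$ with }|y-\psi|=o(\rho).
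\end{equation}
If $\rho$ is not small, take $\psi=\varphi$. If $\rho$ is small and $|y-\psi|=O(\rho)$, then $u$ is eventually in a ball tube of scale $\rho$ around the graph of $\psi$. By Proposition \ref{P:tube}, $z$ converges. Hence $(y-\psi)/\rho$ has a limit $y_\infty$, and $\psi+\rho y_\infty$ is as required.

\step{Step 1: one $\psi$ works in \eqref{E:center} for all $\rho\in\D$.} Call a definable set $Z\subset\R^N$ \emph{close} if $\dist(u,Z)=o(\rho)$ for all $\rho\in\D$. Suppose that $Z$ is not close, so that this fails for some $\rho$, and take $\psi$ from \eqref{E:center}. The germ $\dist((x,\psi(x)),Z)$ is not $o(\rho)$. Hence $\rho=O(\dist(u,Z))$ at \emph{all} late times. In particular, if a finite union is close, so is one of its members.

Let $S$ be a close set of minimal dimension $k'$. After decomposing it and permuting the coordinates, we may assume that $S$ is the graph of a $C^1$ map $\varphi'$, with bounded derivative, over an open set $G\subset\R^{k'}$. Write $u=(x',y')$ accordingly. Let $Z\subset\R^{k'}$ be a nonempty closed definable set of dimension $<k'$ containing $\partial G$. The part $\widetilde Z$ of $\overline S$ over $Z$ has dimension $<k'$, so it is not close. Therefore $\dist(u,\widetilde Z)$ is eventually positive, and $\dist(u,S)=o(\dist(u,\widetilde Z))$.

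For a point $(x'',\varphi'(x''))$ of $S$, the distance to $\widetilde Z$ is $O(\dist(x'',Z))$, as one sees by lifting a shortest segment from $x''$ to $Z$. Taking this point within $2\dist(u,S)$ of $u$, we find that eventually $x'\in G\setminus Z$, and that $|y'-\varphi'(x')|=o(\dist(x',Z))$. Thus $S$ is an approximating graph, and $k'\le k$.

It follows that, in the coordinates $(x,y)$, $S$ is covered by finitely many graphs $y=\psi(x)$ over open cells, and by a set lying over a lower dimensional subset of $\R^k$. The last set is not close, because radii belong to $\D$. So one of the graphs is close: there is $\tilde x(t)$ with $|\tilde x-x|+|\psi(\tilde x)-y|=o(\rho)$ for all $\rho\in\D$. Then $\tilde x$ tends to $p$, $\psi-\varphi$ is small, and $d\psi=O(1)$. Hence $|y-\psi(x)|=o(\rho)$ for all $\rho\in\D$. We rename this map $\varphi$ and put $v=y-\varphi(x)$.

By the definition of $\D$, Lemma \ref{L:scale} applies:
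\begin{equation}\label{E:cut}
|v|/\rho\to0\ \hbox{ if }\rho\in\D,\qquad|v|/\rho\to+\infty\ \hbox{ if }0<\rho\notin\D .
\end{equation}

\step{Step 2: $v$ vanishes at arbitrarily late times.} Suppose not. By \eqref{E:cut}, the base point of the cylinder tube tends to $p'$. By Proposition \ref{P:tube} the angular coordinate converges, and hence so does $v/|v|$. Rotate the $y$-space so that the limit is the first basis vector. Then $(x,v_1)$ tends to $p'$, and $v_i=o(v_1)$ for $i\ge2$.

By \eqref{E:rad}, the distance from $(x,v_1)$ to any definable set of dimension $\le k$ is eventually at least a positive multiple of $v_1$. The same is true of $(x,y_1)$, because $d\varphi_1=O(1)$. So $(\varphi_2,\dots,\varphi_l)$, viewed as a function of $(x,y_1)$, is an approximating graph of dimension $k+1$. This contradicts the maximality of $k$.

\step{Step 3: $v=0$ eventually.} By Step 2 and \eqref{E:cut}, $\D=K_{>0}$, and the graph of $\varphi$ lies in $M$ near $p$. We have $\dot v=\Psi(u)$, where $\Psi$ is definable and locally Lipschitz on the part of $M$ over a member of $p$. Suppose that some component $\Psi_i(x,\varphi(x))$ is a nonzero germ. By continuity and definable choice, $\Psi_i$ has a constant nonzero sign on $M\cap\{|v|\le\rho\}$ for some $\rho\in K_{>0}=\D$. Then $v_i$ is eventually strictly monotone, contrary to Step 2. Thus $\Psi$ vanishes on the graph near $p$. Near each late zero of $v$ we then have $|\dot v|\le L|v|$, so $v=0$ eventually. \hfill$\square$

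\section{Gradient flows in logarithmic coordinates}\label{S:log}

\begin{theorem}\label{T:log}
Let $M\subset\R^N$ be a $C^2$ submanifold and let $F\in C^1(M)$ have locally Lipschitz gradient. Assume that $\{(e^{u_1},\dots,e^{u_N},F(u))\mid u\in M\}$ is definable. Let $u(t)$ be a solution of $\dot u=-\nabla_MF(u)$ along which $F$ is bounded below. If a linear form $\ell$ is bounded above along $u$, then $e^{\ell(u(t))}$ has finite total variation.
\end{theorem}

\subsection{Asymptotic cones}

In this section some variables are declared \emph{logarithmic}. A set or map is \emph{log-definable} if it becomes definable when these variables are exponentiated. Since all real powers are definable, linear changes of the logarithmic variables are allowed. For a single set, the first assertion below is essentially in \cite{Al}; we need it in families.

\begin{lemma}\label{L:cone}
Let $Z_\lambda\subset\R^n$ be a log-definable family of nonempty sets, all $n$ variables being logarithmic. Each $Z_\lambda$ is at finite Hausdorff distance from a finite union $Z_\lambda^\infty$ of closed polyhedral cones, and only finitely many sets $Z_\lambda^\infty$ occur. If $v_j\in Z_\lambda$, $\tau_j\to+\infty$ and $v_j/\tau_j\to q$, then $q\in Z^\infty_\lambda$. For every $q\in Z^\infty_\lambda$ there is a log-definable curve $v(\tau)=\tau q+O(1)$ in $Z_\lambda$, with $v'(\tau)\to q$.
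\end{lemma}
\begin{proof}
We prove the first assertion for the sets $\log\xi(Y_\lambda)$, where $Y_\lambda\subset\R^m$ is a definable family and $\xi$ is a definable map with positive components, which may depend on $\lambda$. We use induction on $m$, the case $m=0$ being trivial. On a cell of a preparation,
$$\log\xi=\log a(y')+\nu\log|y_m-\vartheta(y')|+O(1),\qquad\nu\in\R^n,$$
with $\nu=0$ if the cell is a graph. After refinement, $\log|y_m-\vartheta|$ ranges over an interval whose endpoints are logarithms of definable functions of $y'$, one of them possibly infinite. Apply the induction hypothesis to the vector formed by $\log a$ and the finite endpoints. Up to finite Hausdorff distance, the image of the cell is then the set of points $v+\nu\tau$, with $\tau$ between the endpoints, where $v$ and the endpoints range over one of finitely many unions of polyhedral cones. This set is again such a union.

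The second assertion is immediate. The third follows from definable choice and the growth property of section \ref{S:def}.
\end{proof}

An identity between differentials is said to \emph{hold on} a log-definable set if it holds along each log-definable curve in the set, off finitely many points. Below, $u,s,v,\tau$ are logarithmic variables and $w,\nu,\nu_0$ are ordinary ones.

\begin{lemma}\label{L:loj}
If $\ip\nu{du}=\nu_0\,ds$ holds on a log-definable set, then $|\nu_0|\le L|\nu|$ at all its points with $s$ large enough.
\end{lemma}
\begin{proof}
Otherwise, for every $\lambda>0$ and all sufficiently large $s$, there are points with $|\nu_0|>\lambda|\nu|$. Choose among them a log-definable family of curves $u_\lambda(s)$. Then $|\lim_su_\lambda'(s)|\ge\lambda$. But only finitely many exponents occur in a definable family.
\end{proof}

\begin{lemma}\label{L:limit}
Let $\Lambda$ be a log-definable set of triples $(\tau,v,w)$ with $w$ bounded. Let $\Lambda_\infty$ be the set of limits of $(v,w)$ along sequences in $\Lambda$ with $\tau\to+\infty$.\\
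{\rm (i)} There is $\delta>0$ such that $\dist((v,w),\Lambda_\infty)=O(e^{-\delta\tau})$ at the points of $\Lambda$ with $\tau$ large and $|v|\le\delta\tau$.\\
{\rm (ii)} If $\omega$ is continuous and $\ip{\omega(w)}{dv}=0$ holds on each slice $\tau={\rm const}$ of $\Lambda$, then it holds on $\Lambda_\infty$.
\end{lemma}
\begin{proof}
(i) Let $\Delta$ be the distance to $\Lambda_\infty$, truncated at $1$, with $|v_i-v_i'|$ replaced by $|e^{v_i-v_i'}-1|$ to make it definable. If (i) fails, there is a sequence with $\tau\to+\infty$ and $(v,\log\Delta)/\tau\to0$. By Lemma \ref{L:cone}, there is then one with $\tau\to+\infty$ and $(v,\log\Delta)$ bounded. It has a limit point in $\Lambda_\infty$, a contradiction.

(ii) By definable choice, a log-definable curve in $\Lambda_\infty$ is the pointwise limit of a log-definable family of curves in the slices. By o-minimality, their derivatives converge to its derivative off finitely many points.
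\end{proof}

\subsection{Induction on time scales}

Let $E$ be a Euclidean space. Call a locally Lipschitz curve $u:[s_0,+\infty)\to E$ \emph{admissible} if, for some $\delta>0$ and almost all large $s$, the point $(u,s,w)$ with $w=du/ds$ is within $O(e^{-\delta s})$ of a log-definable set $\Lambda$ on which
\begin{equation}\label{E:leg}
\ip w{du}=|w|^2\,ds
\end{equation}
holds. A nonconstant trajectory as in Theorem \ref{T:log} is admissible for the parameter $s=-\log(F-\lim_tF(u(t)))$. Indeed, $w=\nabla_Ms/|\nabla_Ms|^2$, and we may take for $\Lambda$ the graph of $(s,w)$ over the part of $M$ where they are defined. Theorem \ref{T:log} is thus contained in the next statement.

\begin{proposition}
If $u$ is admissible and the linear form $\ell$ is bounded above along $u$, then $e^{\ell(u)}$ has finite total variation.
\end{proposition}
\begin{proof}
We argue by induction on $\dim E$, the case $E=\{0\}$ being trivial. The number $\delta$ may decrease during Steps 1--3. By Lemma \ref{L:loj}, we may assume that $w$ is bounded on $\Lambda$. Then $q=u/s$ is bounded along the curve.

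\step{Step 1: $q$ converges.} For $w_0\in E$ and $\varepsilon>0$, let $Z$ be the set of $(u,s)$ such that $(u,s,w)\in\Lambda$ for some $w$ with $|w-w_0|\le\varepsilon$. Put $Q(w_0,\varepsilon)=\{q\mid(q,1)\in Z^\infty\}$, which is empty if $Z$ is. By Lemma \ref{L:cone}, only finitely many such sets occur, so $Q(w_0,\varepsilon)$ equals a set $Q(w_0)$ for all small $\varepsilon$. Applying \eqref{E:leg} to the curves of that lemma and letting $\varepsilon\to0$, we get
$$
\ip{w_0}q=|w_0|^2\quad\hbox{for all }q\in Q(w_0).
$$
The set $\Pi=\{q\mid q\in Q(q)\}$ is finite. Indeed, if $q_1,q_2\in\Pi$ and $Q(q_1)=Q(q_2)$, then $|q_1|^2=\ip{q_1}{q_2}=|q_2|^2$, so $q_1=q_2$.

Outside a null set of values of $s$, every cluster point $(q,w)$ of the curve satisfies $q\in Q(w)$. With primes denoting $d/d\log s$, we therefore have
$$
q'=w-q,\qquad(|q|^2)'=-2|q'|^2+2(|w|^2-\ip wq)=-2|q'|^2+o(1).
$$
Moreover, for each $\varepsilon>0$ there is $c_\varepsilon>0$ such that eventually $|q'|\ge c_\varepsilon$ whenever $\dist(q,\Pi)\ge\varepsilon$. At such times $(|q|^2)'\le-c_\varepsilon|q'|\le-c_\varepsilon^2$. So $q$ keeps returning to the $\varepsilon$-neighborhood of $\Pi$.

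Fix $\varepsilon_0$, small compared with the distances between the points of $\Pi$. A late excursion from the $\varepsilon$-neighborhood that reaches distance $\varepsilon_0$ from $\Pi$ lowers $|q|^2$ by at least $c_{\varepsilon_0/2}\,\varepsilon_0/2$, whatever $\varepsilon<\varepsilon_0/2$ is. For small $\varepsilon$, it therefore ends near a point of $\Pi$ of strictly smaller norm. The other excursions return to the same point of $\Pi$. Hence only finitely many excursions reach distance $\varepsilon_0$, and $q$ has a limit $\bar q$.

\step{Step 2: an exponential estimate.} We claim that
\begin{equation}\label{E:exp}
\Delta:=\big|\ip w{\bar q}-|w|^2\big|=O(e^{-\delta s})
\end{equation}
along the curve, and at the nearby points of $\Lambda$. Otherwise $(u,s,\log\Delta)/s\to(\bar q,1,0)$ along a sequence in $\Lambda$. Lemma \ref{L:cone} then gives a curve in $\Lambda$ with $du/ds\to\bar q$ and $\Delta$ bounded away from $0$. This contradicts \eqref{E:leg}.

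If $\bar q=0$, then $w$ decays exponentially and $u$ has finite length. If $\ell(\bar q)\neq0$, then $\ell(u)\sim\ell(\bar q)s$, so $\ell(\bar q)<0$ and the derivative of $e^{\ell(u)}$ decays exponentially. In both cases we are done. Assume now that $\bar q\ne0$ and $\ell(\bar q)=0$, and write
$$
u=\tau\bar q+v,\qquad w=\beta\bar q+w^\perp,\qquad m=s-\tau,\qquad v,w^\perp\in\bar q^{\,\perp}.
$$
Then $\ell(u)=\ell(v)$, $\tau\sim s$, $(v,m)=o(s)$, $dv/ds=w^\perp$ and $dm/ds=1-\beta$.

\step{Step 3: the limit set.} Restrict $\Lambda$ to the points where $\Delta\le e^{-\delta\tau}$. On its slices $\tau={\rm const}$, \eqref{E:leg} reads $\ip{w^\perp}{dv}=|w|^2dm$. By Lemma \ref{L:limit}, $(v,m,w)$ is within $O(e^{-\delta s})$ of a log-definable set $\Lambda_\infty$ on which this identity holds and $\Delta=0$. Thus, on $\Lambda_\infty$,
\begin{equation}\label{E:inf}
|w^\perp|^2=\beta(1-\beta)|\bar q|^2,\qquad0\le\beta\le1,\qquad\ip{w^\perp}{dv}=\beta|\bar q|^2\,dm .
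\end{equation}
Along the curve it follows that
\begin{equation}\label{E:mdot}
|w^\perp|^2\le|\bar q|^2\,dm/ds+O(e^{-\delta s}).
\end{equation}
So $m$ has a limit $m_\infty\in(-\infty,+\infty]$. Define $G=e^{-m}-e^{-m_\infty}$. Where $G>0$, put $\sigma=-\log G$ and $\Theta=Ge^m\in(0,1]$, so that $dm=\Theta\,d\sigma$. By \eqref{E:inf} and Lemma \ref{L:loj}, there is $G_0>0$ such that $\beta\Theta\le L|w^\perp|$ on $\Lambda_\infty\cap\{0<G\le G_0\}$. On this set $G=O(\Theta)$, and therefore
\begin{equation}\label{E:gap}
1-\beta\ge cG^2\quad\hbox{for some }c>0.
\end{equation}
Let $\Lambda'$ consist of the triples $\big(v,\sigma,\Theta w^\perp/(1-\beta)\big)$ coming from this set, together with all triples $(v,\sigma,0)$. By \eqref{E:inf}, the identity \eqref{E:leg} holds on $\Lambda'$.

\step{Step 4: a new admissible curve.} Put $\gamma=\delta/6$. Along the curve, let $J=\{s\mid G>e^{-\gamma s}\}$, and redefine $\sigma=-\log\max(G,e^{-\gamma s})$. Then $\sigma\le\gamma s$ and $\sigma\to+\infty$. For large $s\in J$, \eqref{E:gap} at the nearby point of $\Lambda_\infty$ gives $dm/ds\ge\frac c2e^{-2\gamma s}$. Hence $s\mapsto\sigma$ is eventually increasing and locally bi-Lipschitz. On $J$ we have $dv/d\sigma=\Theta w^\perp/(1-\beta)$, so $(v,\sigma,dv/d\sigma)$ is within $O(e^{-(\delta-5\gamma)s})=O(e^{-\sigma})$ of $\Lambda'$.

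If $m_\infty=+\infty$, then $J$ contains all large $s$, because $m=o(s)$. Otherwise, for $s\notin J$ we have $m_\infty-m(s)\le Le^{-\gamma s}$, so that $\int_s^\infty|w^\perp|^2=O(e^{-\gamma s})$ by \eqref{E:mdot}. Applying the Cauchy--Schwarz inequality on unit intervals, we find in both cases
$$
\int_{[s,\infty)\setminus J}|w^\perp|=O(e^{-\gamma s/2})=O(e^{-\sigma/2}).
$$
Put $\tilde v=v+\int_{[s,\infty)\setminus J}w^\perp$. Its derivative equals that of $v$ almost everywhere on $J$, and vanishes almost everywhere off $J$. Consequently $\tilde v$, parametrized by $\sigma$, is an admissible curve in $\bar q^{\,\perp}$, with the set $\Lambda'$. By induction, $e^{\ell(\tilde v)}$ has finite variation. Since $v-\tilde v$ has finite length, $e^{\ell(u)}=e^{\ell(v)}$ has finite variation too.
\end{proof}

\end{document}
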